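\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\one}{\mathbf{1}}
\begin{document}

\title[Unions of removable sets]{Quasiconformal removability is not preserved by unions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact set in $\R^n$ is removable if every homeomorphism of $\R^n$ which is quasiconformal off the set is quasiconformal. For every $n\geq5$ we construct two removable compact sets whose union is not removable. We also show that in these dimensions removability is not a local property, and that a non-removable set need not contain a totally disconnected non-removable compact subset. This answers negatively, for $n\geq5$, three questions which have positive answers in the plane.
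\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Unions of removable sets}

Removability problems for quasiconformal maps arise in conformal welding, in complex dynamics and in the rigidity of circle domains, see the survey \cite{You}. A compact set $F\subset\R^n$ is \emph{(quasiconformally) removable} if every homeomorphism of $\R^n$ which is quasiconformal (QC) on $\R^n\setminus F$ is QC on $\R^n$. Sets of $\sigma$-finite $(n-1)$-measure are removable \cite[Theorem 35.1]{Vai}, and so are boundaries of John domains \cite{JS}. Non-removable sets in space include the Cantor sets of Bishop \cite{Bis98} and, by a theorem of Ntalampekos and Wu \cite{NW}, all Sierpi\'nski spaces. The following question is well known, cf. \cite{JS,You,Nta24}.

\begin{question}\label{q:union}
Is the union of two removable compact sets removable?
\end{question}

The earlier results point to a positive answer. Ntalampekos showed that closed sets which are countably negligible for extremal distances (CNED) form a class of removable sets which contains the examples above and is stable under unions \cite{Nta24}. Very recently it was shown that in the plane every removable compact set is CNED, see \cite{Nta26} and the references there. This settles Question \ref{q:union} for $n=2$. We show that in high dimensions the answer is the opposite one.

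\begin{theorem}\label{thm:union}
For every $n\geq5$ there are two removable compact sets in $\R^n$ whose union is not removable.
\end{theorem}

\subsection{Local removability and totally disconnected subsets}

We say that $F$ is \emph{removable in a domain $\Omega$} if every embedding $\Omega\to\R^n$ which is QC on $\Omega\setminus F$ is QC on $\Omega$. The problem of \emph{local removability} asks whether a removable set is removable in every domain. A related question of Bishop \cite[Question 4]{Bis94}, posed in the plane, asks whether every non-removable compact set has a totally disconnected non-removable compact subset. For $n=2$ both answers are positive by \cite{Nta24,Nta26}.

\begin{theorem}\label{thm:local}
For every $n\geq5$ there is a removable compact set in $\R^n$ which is not removable in some ball.
\end{theorem}

\begin{theorem}\label{thm:cantor}
For every $n\geq5$ there is a non-removable compact set in $\R^n$ all of whose totally disconnected compact subsets are removable.
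\end{theorem}

The three theorems come from a single example.

\begin{theorem}\label{thm:main}
For every $n\geq5$ there is a compact set $E\subset\R^n$ of measure zero with the following properties.
\begin{itemize}
\item[(i)] Every component of $E$ meets both of the half-spaces $\{q_1\geq3\}$ and $\{q_1\leq-3\}$.
\item[(ii)] There is a homeomorphism of $\R^n$ which is QC on $\R^n\setminus E$, but is not QC on a certain ball contained in $\{q_1>0\}$.
\item[(iii)] Every compact subset of $E$ which contains no component of $E$ is removable.
\end{itemize}
\end{theorem}

Indeed, by (i) and (iii) the halves $E\cap\{q_1\geq0\}$ and $E\cap\{q_1\leq0\}$ are removable, as is every totally disconnected compact subset of $E$. By (ii), $E$ is not removable, and the first half is not removable in a ball. Our method does not cover the dimensions $3$ and $4$, see Section \ref{sec:remarks}.

\subsection{Slits, fibers and closed walls}

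The role of closed fibers in the proof is suggested by Hakobyan's work on co-Hopfian slit spaces \cite{Hak}, which builds on Merenkov's slit carpet \cite{Mer}. There a space is fibered by vertical curves and is cut along slits parallel to them. An estimate in thin collars of the slits shows that the non-vertical curves have vanishing modulus, and this forces quasisymmetric maps to respect the fibers. The global behavior of these maps then depends on whether the fibers are closed up by doubling.

We use a loosely similar mechanism to make rigidity travel over long distances. The set $E$ is a limit of nested closed hypersurfaces, each fibered by circles. Its non-removability comes from sliding the two sides of every hypersurface along the circles. To one side of a hypersurface we attach long handles, which are pinched along parallel slits so that only thin rods remain between the slits. The other side fills the collars of the slits. A collar estimate shows that a map of bounded distortion cannot drag a rod across a slit. Thus, if a rod is held in place at one point, it is held in place along its whole length. Deleting a small piece of the hypersurface holds all the rods, and then the two sides can neither slide nor separate.

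The collar estimate of \cite{Hak} concerns curves, while ours concerns differential forms, so we prove it from scratch. Two ideas are borrowed from elsewhere. Linking as an obstruction to quasiconformal deformation appears in Freedman--Skora \cite{FS} and Heinonen--Wu \cite{HW}, and Lemma \ref{lem:link} is a localized version of the bound of helicity by conformal energy, cf. Freedman--He \cite{FH}. To keep the distortion of the sliding map bounded we use the corrugations of Nash \cite{Nash} and Kuiper \cite{Kui}.

Section \ref{sec:prelim} contains the background material. In Section \ref{sec:construction} we state the Main Estimate and a corrugation lemma, and use them to construct $E$. Parts (ii) and (iii) of Theorem \ref{thm:main} are proved in Sections \ref{sec:nonremovable} and \ref{sec:removable}. The two lemmas are proved in Sections \ref{sec:estimate} and \ref{sec:corrugation}. Section \ref{sec:remarks} contains remarks and open problems.

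\section{Background and Preliminaries}\label{sec:prelim}

We write $|A|$ for the Lebesgue measure of $A$. Let $\T=\R/\mathbb{Z}$, and let $M=\R^{n-1}\times\T$ carry the flat product metric. The maps $T_c(x,z)=(x,z+c)$ are called \emph{rotations}. A Riemannian metric is \emph{invariant} if it is preserved by all rotations. Two metrics are \emph{$\lambda$-close} if the lengths which they assign to any vector differ by a factor of at most $\lambda$.

\subsection{QC maps}

An \emph{embedding} is a continuous injective map. An embedding $f$ of an open subset of $\R^n$ or $M$ into $\R^n$ is \emph{$K$-QC} if $f\in W^{1,n}_{loc}$ and $|Df|^n\leq K|J_f|$ a.e., where $|Df|$ is the operator norm. The inverse of such a map is $K^{n-1}$-QC, and the change of variables formula holds. We refer to \cite{Vai,IM} for these facts.

\begin{lemma}\label{lem:osc}
Let $f$ be an embedding of $B(p,200r)$ into $\R^n$, let $G\subset B(p,199r)$ be connected, and let $0<c<1$. If $f$ is $K$-QC on the $cr$-neighborhood of $G$, then
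\[
\diam f(G)\leq C(n,K,c)\,|f(B(p,200r))|^{1/n}.
\]
\end{lemma}

\begin{proof}
If $f$ is $K$-QC on a ball $2B$, then Gehring's oscillation inequality gives $(\diam f(B))^n\leq C\int_{2B}|Df|^n\leq CK|f(2B)|$, cf. \cite{IM}. Cover $G$ by at most $C(n,c)$ balls of radius $cr/2$ centered on $G$. Since $G$ is connected, $\diam f(G)$ is at most the sum of the diameters of their images.
\end{proof}

\subsection{Differential forms and linking}

For a $k$-form $\omega$ we denote by $\|\omega\|$ its $L^{n/k}$ norm. This norm is invariant under similarities. If $f$ is $K$-QC on $\Omega$ and $\omega$ is a form on $\Omega$, let $f_*\omega=(f^{-1})^*\omega$, extended by zero to $\R^n$. A change of variables gives
\begin{equation}\label{eq:push}
\|f_*\omega\|\leq C(n,K)\|\omega\|.
\end{equation}
If $\omega$ is smooth and compactly supported, then $df_*\omega=f_*d\omega$ as distributions, as one sees by mollifying $f^{-1}$.

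We also use the Hardy--Littlewood--Sobolev inequality \cite[Chapter V]{Ste}. Put $I(u,v)=\iint|u(q)||v(q')||q-q'|^{1-n}\,dq\,dq'$. If $p,p'>1$ and $1/p+1/p'=1+1/n$, then
\begin{equation}\label{eq:HLS}
I(u,v)\leq C(n,p)\|u\|_{L^p}\|v\|_{L^{p'}}.
\end{equation}

\begin{lemma}\label{lem:link}
For $n\geq4$ and $K\geq1$ there are constants $c_0,C>0$ with the following property. Let $f$ be an embedding of a domain in $M$ into $\R^n$ which is $K$-QC on an open subset $\Omega$. Let $\omega$ and $\eta$ be smooth forms of degrees $2$ and $n-2$, compactly supported in $\Omega$, with $|\int\omega\wedge\eta|=1$. Suppose that $A\subset\Omega$ is compact and
\begin{equation}\label{eq:small}
\|d\omega\|\,\|\eta\|+\|\one_{\Omega\setminus A}\,\omega\|\,\|d\eta\|\leq c_0.
\end{equation}
Then, for every ball $B\supset A\cup\supp d\eta$ in the domain of $f$,
\[
\dist\big(f(A),f(\supp d\eta)\big)^{n-1}\leq C\,\|\one_A\,\omega\|\,\|d\eta\|\,|f(B)|^{(n-1)/n}.
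\]
\end{lemma}

\begin{proof}
Let $\omega'$ and $\eta'$ be smooth compactly supported forms on $\R^n$ of degrees $2$ and $n-2$. Writing $\Delta^{-1}$ for the Newtonian potential, we have $\eta'=dd^*\Delta^{-1}\eta'+d^*\Delta^{-1}d\eta'$. The kernel of $d^*\Delta^{-1}$ is bounded by $C|q-q'|^{1-n}$. Hence an integration by parts in the first term gives
\begin{equation}\label{eq:hodge}
\Big|\int\omega'\wedge\eta'\Big|\leq C\,I(d\omega',\eta')+C\,I(\omega',d\eta').
\end{equation}
The pairs $(\frac n3,\frac n{n-2})$ and $(\frac n2,\frac n{n-1})$ are admissible in (\ref{eq:HLS}). So, by mollification, (\ref{eq:hodge}) holds for $\omega'=f_*\omega$ and $\eta'=f_*\eta$. For these forms the left side equals $1$, since $J_f$ does not change sign. By (\ref{eq:push}), (\ref{eq:HLS}) and (\ref{eq:small}),
\[
1\leq C(n,K)\,c_0+C\,I\big(f_*(\one_A\omega),f_*d\eta\big).
\]
Choose $c_0$ so that the first term is at most $1/2$. The second term is at most
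\[
C\dist\big(f(A),f(\supp d\eta)\big)^{1-n}\,\|f_*(\one_A\omega)\|_{L^1}\|f_*d\eta\|_{L^1}.
\]
Both of these forms vanish off $f(B)$, so H\"older's inequality and (\ref{eq:push}) complete the proof.
\end{proof}

\subsection{Walls and layers}

A \emph{wall} is a compact connected smooth hypersurface $S\subset\R^{n-1}$ without boundary. Its complement has two components, the \emph{inside} and the \emph{outside} of $S$. A \emph{layer} around $S$ is a set $\{x:\dist(x,S)\leq t_0\}$, where $t_0>0$ is smaller than the normal injectivity radius of $S$. A layer is foliated by \emph{normal segments}.

\begin{lemma}\label{lem:wall}
Let $X^-,X^+\subset\R^{n-1}$ be disjoint, closed, connected and nonempty, and suppose that their union has bounded complement. Then some wall separates $X^-$ from $X^+$.
\end{lemma}

\begin{proof}
Take a smooth function equal to $0$ on $X^-$ and to $1$ on $X^+$, and a regular value in $(0,1)$. The level set is a finite union of walls. A generic path from $X^-$ to $X^+$ crosses one of them an odd number of times. That wall separates the endpoints, and hence separates $X^-$ from $X^+$.
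\end{proof}

\section{The set $E$: Definition and Properties}\label{sec:construction}

From now on $n\geq5$.

\subsection{Two ways to modify a wall}

The first lemma replaces a wall by one whose sides lock together as soon as a small piece of it is deleted.

\begin{lemma}[\textbf{Main Estimate}]\label{lem:main}
Let $V$ be the interior of a layer around a wall $S$, and let $N_0\in\mathbb{N}$, $K\geq1$ and $\eps>0$. Then there are a wall $S^*$, an open set $W$ with $S^*\subset W\subset V$, a diffeomorphism $h$ of $M$, and a compact set $Z\subset V\times\T$ containing $h(W\times\T)$, such that the following hold.
\begin{itemize}
\item[(a)] A point not in $V$ is inside $S^*$ if and only if it is inside $S$.
\item[(b)] $h$ is supported in $V\times\T$, commutes with $T_{1/N_0}$, and moves points by less than $\eps$.
\item[(c)] Let $F\subset h(W\times\T)$ be a compact set which misses $B(p_0,\eps)$ for some $p_0\in S\times\T$. Let $f:V\times\T\to\R^n$ be a bounded embedding which is $K$-QC off $F$. Then there is a map $f^\sharp\in W^{1,1}_{loc}(V\times\T,\R^n)$, with values in the convex hull of $f(V\times\T)$, such that $f^\sharp=f$ off $Z$ and
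\[
\int_Z|Df^\sharp|\leq\eps\,|f(V\times\T)|^{1/n}.
\]
\end{itemize}
\end{lemma}

Pulling a metric back by $h$ destroys its invariance. The second lemma nearly restores it close to the new wall.

\begin{lemma}\label{lem:corrugation}
Let $W$ be an open neighborhood of a wall $S$, and let $g$ be a smooth metric on $W\times\T$ preserved by $T_{1/N_0}$. Given $\eps>0$ and $\lambda>1$, there are a diffeomorphism $h'$ of $M$ and a layer $U\subset W$ around $S$ such that
\begin{itemize}
\item[(a)] $h'$ is supported in $W\times\T$, commutes with $T_{1/N_0}$, and moves points by less than $\eps$;
\item[(b)] on $U\times\T$ the metric $(h')^*g$ is $\lambda$-close to an invariant metric.
\end{itemize}
\end{lemma}

\subsection{Constructing $E$}\label{sec:step}

For $x_1>0$ let
\[
H_0(x,z)=(x_1\cos2\pi z,\;x_1\sin2\pi z,\;x_2,\ldots,x_{n-1}).
\]
This is a diffeomorphism onto an open subset of $\R^n$, and it pulls the Euclidean metric $g_{\mathrm{euc}}$ back to an invariant metric. Let $\calS_0$ consist of the unit sphere $S_0\subset\R^{n-1}$ centered at $(3,0,\ldots,0)$, with the layer $U(S_0)=\{\dist(x,S_0)\leq1/10\}$.

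We construct families $\calS_k$ of $2^k$ walls $S$ with pairwise disjoint layers $U(S)$, and diffeomorphisms $H_k$ with the same domain and range as $H_0$. We write
\[
U_k=\bigcup_{S\in\calS_k}U(S),\qquad E_k=H_k(U_k\times\T).
\]
The following properties will hold for every $k\geq0$.
\begin{itemize}
\item[(E1)] Each $S\in\calS_k$ has two \emph{children} $S^*\in\calS_{k+1}$, with $U(S^*)\subset\Int U(S)$. A point not in $\Int U(S)$ is inside $S^*$ if and only if it is inside $S$.
\item[(E2)] $H_{k+1}=H_k\circ h_{k+1}$, where $h_{k+1}$ is supported in $\Int U_k\times\T$ and commutes with $T_{2^{-k-2}}$.
\item[(E3)] On $U_k\times\T$ the metric $H_k^*g_{\mathrm{euc}}$ is $2^{1-2^{-k}}$-close to an invariant metric $g_k$.
\item[(E4)] If $\ell$ is a normal segment of a layer $U(S)$, $S\in\calS_k$, and $z\in\T$, then $\diam H_k(\ell\times\{z\})<2^{-k}$. For $k\geq1$ we have $|E_k|\leq2^{-k}$.
\end{itemize}

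Suppose that $\calS_k$ and $H_k$ are given. Let $L\geq1$ bound $|DH_k|$ and $|(DH_k)^{-1}|$ on $U_k\times\T$, and put
\begin{equation}\label{eq:parameters}
K=(k+1)L^{2n},\qquad N_0=2^{k+2},\qquad 0<\eps\leq2^{-2k-1}L^{-n-1}.
\end{equation}
We take $\eps$ so small that $H_k$ maps each ball of radius $2\eps$ centered in $U_k\times\T$ to a set of diameter less than $2^{-k}$.

For each $S\in\calS_k$ choose two walls parallel to $S$, with disjoint layers contained in $\Int U(S)$. We call them the \emph{auxiliary walls of step $k$}. Let $\tilde S$ be one of them, and let $V$ be the interior of its layer. Lemma \ref{lem:main}, applied to $\tilde S$ with the parameters (\ref{eq:parameters}), gives $S^*,W,h$ and $Z$. The metric $g=h^*g_k$ on $W\times\T$ is preserved by $T_{1/N_0}$. Lemma \ref{lem:corrugation}, applied to $S^*$ and $g$ with $\lambda=2^{2^{-k-1}}$, gives $h'$ and a layer $U(S^*)\subset W$.

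Let $\calS_{k+1}$ consist of the walls $S^*$. Let $h_{k+1}$ be $h\circ h'$ on each $V\times\T$, and the identity elsewhere. Then (E1)--(E3) hold, and (E4) holds after we make the new layers thinner. Since $h'$ preserves $W\times\T$, we also have
\begin{equation}\label{eq:inW}
H_k^{-1}(E_{k+1})\cap(V\times\T)\subset h(W\times\T).
\end{equation}

By (E1) and (E2) the compact sets $E_k$ decrease. We define
\[
E=\bigcap_{k\geq0}E_k.
\]
By (E4), $|E|=0$. The maps $h_{k+1}$ move points by less than $2\eps$, so both $H_k$ and $H_k^{-1}$ converge uniformly. Hence $H=\lim H_k$ is a homeomorphism. Each $h_j$ with $j>k$ preserves $U(S)\times\T$ for $S\in\calS_k$, and is the identity outside $\Int U_k\times\T$. Therefore $H=H_0$ outside $\Int U_0\times\T$, and $E_k=H(U_k\times\T)$.

\subsection{Components of $E$}

The components of $E$ are the continua $\bigcap_kH_k(U(S_k)\times\T)$, where $S_{k+1}$ is a child of $S_k$ for all $k$. The point $(3,0,\ldots,0)$ is inside every wall and $(5,0,\ldots,0)$ is outside every wall. Hence each $H_k(S_k\times\T)$ meets both segments $\{(q_1,0,\ldots,0):3\leq\pm q_1\leq5\}$ in $\R^n$. By compactness so does each component of $E$. This proves Theorem \ref{thm:main}(i).

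\begin{lemma}\label{lem:dense}
Let $S\in\calS_k$, and let $\tilde S\subset U(S)$ be an auxiliary wall of step $j\geq k$. Then every point of $H_k(U(S)\times\T)$ is within $2^{-k}$ of $H_j(\tilde S\times\T)$.
\end{lemma}

\begin{proof}
By (E1), $\tilde S\times\T$ separates the two boundary components of $U(S)\times\T$. The map $H_k^{-1}\circ H_j$ is a homeomorphism of $U(S)\times\T$ fixing its boundary. So the image of $\tilde S\times\T$ under this map meets every segment $\ell\times\{z\}$ as in (E4).
\end{proof}

\section{$E$ is not removable}\label{sec:nonremovable}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
For $x\in\R^{n-1}$ let
\[
v_k(x)=2^{-k-1}\,\#\{S\in\calS_k: x\text{ is inside }S\}.
\]
By (E1) we have $|v_{k+1}-v_k|\leq2^{-k-1}$, and $v_j=v_k$ outside $\Int U_k$ for $j\geq k$. The walls in $\calS_k$ are disjoint, so the oscillation of $v_k$ near any point is at most $2^{-k-1}$. Hence $v=\lim v_k$ is continuous. Define
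\[
f(H(x,z))=H(x,z+v(x)).
\]
This map is the identity outside a compact solid torus, and so it extends to a homeomorphism of $\R^n$. Off $E_0$ it is locally a Euclidean isometry.

Let $q=H(x,z)\in E_k\setminus E_{k+1}$, so that $x\in U_k\setminus U_{k+1}$. Near $x$ the function $v$ equals a constant $c\in2^{-k-2}\mathbb{Z}$. By (E2), $T_c$ commutes with $h_j$ for all $j>k$, and hence with $H_k^{-1}\circ H$. Thus near $q$
\[
f=H\circ T_c\circ H^{-1}=H_k\circ T_c\circ H_k^{-1}.
\]
Both $H_k^{-1}(q)$ and its image under $T_c$ lie in $U_k\times\T$. So (E3) gives $|Df(q)|\leq4$ and $|Df(q)^{-1}|\leq4$. Therefore $f$ is QC on $\R^n\setminus E$.

Suppose that $f$ were QC on the unit ball centered at $(2,0,\ldots,0)$. Since $|E|=0$, it would be $4$-Lipschitz there. But $f$ fixes $(1.9,0,\ldots,0)$ and sends $(2.1,0,\ldots,0)$ to $(-2.1,0,\ldots,0)$. This is a contradiction.
\end{proof}

\section{Subsets of $E$ are removable}\label{sec:removable}

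\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $F\subset E$ be a nonempty compact set containing no component of $E$. Let $f$ be a homeomorphism of $\R^n$ which is $K_0$-QC off $F$.

Each component of $E$ has a point $q\notin F$. Choose $k$ with $2^{-k}<\dist(q,F)/2$, and $S\in\calS_k$ with $q\in H_k(U(S)\times\T)$. The last set is a relative neighborhood of the component in $E$, so finitely many such sets cover $E$. By Lemma \ref{lem:dense} there is therefore $d>0$ such that, for all large $k$ and every auxiliary wall $\tilde S$ of step $k$, some $p_0\in\tilde S\times\T$ satisfies $\dist(H_k(p_0),F)>d$.

Take such a $k$ with $2^{-k}<d$ and $k\geq K_0$, and use the notation of Section \ref{sec:step}. The compact set $F'=H_k^{-1}(F)\cap(V\times\T)$ misses $B(p_0,\eps)$, and it lies in $h(W\times\T)$ by (\ref{eq:inW}). By (\ref{eq:parameters}), the map $f\circ H_k$ is $K$-QC on $(V\times\T)\setminus F'$. So Lemma \ref{lem:main}(c) applies to it.

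Let $Z_k\subset E_k$ be the union of the $2^{k+1}$ sets $H_k(Z)$. Define $f_k=(f\circ H_k)^\sharp\circ H_k^{-1}$ on each of them, and $f_k=f$ elsewhere. Since $E\subset Z_k$, we have $f_k\in W^{1,1}_{loc}(\R^n,\R^n)$, and
\[
\int_{Z_k}|Df_k|\leq2^{k+1}L^{n+1}\eps\,|f(E_0)|^{1/n}\leq2^{-k}|f(E_0)|^{1/n}.
\]
The maps $f_k$ are uniformly bounded on $Z_k$, and $|Z_k|\to0$. Hence $f_k\to f$ in $L^1_{loc}$. The a.e. defined differential $Df$ is locally in $L^n$, since $\int_{B\setminus F}|Df|^n\leq K_0|f(B)|$ for every ball $B$. Consequently
\[
\int_{\R^n}|Df_k-Df|\leq\int_{Z_k}|Df_k|+\int_{Z_k}|Df|\longrightarrow0.
\]
Thus $Df$ is the distributional differential of $f$ on $\R^n$. So $f\in W^{1,n}_{loc}(\R^n,\R^n)$, and $f$ is $K_0$-QC.
\end{proof}

\section{Proof of the Main Estimate: Lemma \ref{lem:main}}\label{sec:estimate}

We first describe a model handle and two forms, one on each side of it. We then attach copies of the handle at all points of a net in $S$. Lemma \ref{lem:link} will show that $f$ keeps the two sides of $S\times\T$ close together, and $f^\sharp$ will be obtained by interpolating between them.

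\subsection{The model handle}

Write points of $\R^{n-1}$ as $(\xi,w)$ with $\xi\in\R^{n-2}$, and let $D=\{|\xi|\leq7\}$. The model space is $D\times[-1,6]\times\R$, with coordinates $(\xi,w,z)$. Let $s$ be the polar angle of $(\xi_1,\xi_2)$, and let
\[
\nu=\Big(\sqrt{\xi_1^2+\xi_2^2}-4,\;\xi_3,\ldots,\xi_{n-2}\Big)\in\R^{n-3}.
\]
Then $(s,\nu)$, with $|\nu|\leq2$, are coordinates on a solid torus in $D$. We put $y=(w,z,\nu)\in\R^{n-1}$, and let $J$ be the segment $\{(w,0,0):0\leq w\leq5\}$ in the $y$-space.

Fix parameters $0<\tau<1/2$, $0<a<1/100$, $0<\delta<a/4$ and $0<\varrho<\delta/4$. In the $y$-space consider the sets
\begin{align*}
R&=\{|y|\leq1/32\}\cup\{\dist(y,J)\leq\delta/2\},\\
O&=\{|y|<1/8\}\cup\{\dist(y,J)<\delta\}\cup\{|\nu|<\varrho\}.
\end{align*}
Let $R'$ and $O'$ be the unions of their integer translates in the $z$-direction. Define the disjoint closed sets
\begin{align*}
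\calR&=\{(s,y):y\in R'\},\\
\calL&=\{(s,y):|s-\pi|\leq\tfrac12,\ |\nu|\leq2,\ -\tfrac12\leq w\leq\tfrac{11}2,\ y\notin O'\}.
\end{align*}
They will lie on opposite sides of the new hypersurface. The set $\calR$ consists of parallel thin \emph{rods}, each beginning with a thick ring. Between consecutive rods, the set $\calL$ comes within $\varrho$ of the sheet $\{\nu=0\}$. These places are the \emph{slits} of the handle, and $\{\varrho\leq|\nu|\leq2\varrho\}$ is their \emph{collar}. Finally, let
\[
A=\{|s-\pi|\leq\tfrac14,\ |w|\leq\tfrac14,\ |z|\leq\tfrac14,\ a\leq|\nu|\leq1,\ |y|\geq\tfrac16\}.
\]
For $w^*\in[2,4]$ the \emph{cap at $w^*$} is the set $D\times[w^*-\tau,w^*+\tau]\times[-\delta/8,\delta/8]$.

\begin{lemma}[Collar estimate]\label{lem:collar}
For every $w^*\in[2,4]$ there are smooth forms $\omega$ and $\eta$ of degrees $2$ and $n-2$, compactly supported in the interior of $D\times[-1,6]\times[-\frac12,\frac12]$, with the following properties.
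\begin{itemize}
\item[(a)] $\omega$ is supported in $\calL$, $\eta$ is supported in the union of $\calR$ and the cap at $w^*$, and $d\eta$ is supported in $\{|y|\leq1/64\}$.
\item[(b)] $|\int\omega\wedge\eta|=1$.
\item[(c)] $\|\one_A\omega\|\leq C(n)$, $\|d\eta\|\leq C(n)$ and $\|\eta\|\leq C(n,\delta,\tau)$.
\item[(d)] Off $A$ we have $|\omega|\leq u_0+u_1$, where $u_0$ vanishes for $w>1$ and
\[
\|u_0\|_{L^{n/2}}\leq C(n)\,a^{2(n-3)/n},\qquad\|u_1\|_{L^{n/2}}\leq C(n)\,\delta^{(n-4)/n}.
\]
\item[(e)] $\|d\omega\|\leq C(n,\delta)\,\varrho^{(2n-9)/n}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The form $\omega$.} Fix a $1$-form $\sigma$ in the variable $s$, with integral $1$, supported in $\{|s-\pi|\leq1/4\}$. Choose smooth functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\psi_0(y)=1$ for $|y|\leq1/6$, and $\psi_0(y)=0$ for $|y|\geq1/4$;
\item $\psi_1(y)=1$ for $\dist(y,J)\leq\delta$, $\psi_1(y)=0$ for $\dist(y,J)\geq2\delta$, and $|\nabla\psi_1|\leq C/\delta$;
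\item $\chi(\nu)=0$ for $|\nu|\leq\varrho$, $\chi(\nu)=1$ for $|\nu|\geq2\varrho$, and $|\nabla\chi|\leq C/\varrho$.
\end{itemize}
The function $\psi_0$ does not depend on the parameters. Let
\[
\psi=1-(1-\psi_0)(1-\psi_1),\qquad\omega=\chi\,\sigma\wedge d\psi.
\]
Then $\supp\omega\subset\calL$. We have $|\omega|\leq C|\sigma|(|\nabla\psi_0|+|\nabla\psi_1|)$, and $\psi_1$ vanishes near $A$. So $\|\one_A\omega\|\leq C$. Moreover, off $A$ we have $|\omega|\leq u_0+u_1$ with
\[
u_0=C\,\one_{\{|y|\leq1/4,\ |\nu|<a\}},\qquad u_1=C\delta^{-1}\one_{\{\dist(y,J)\leq2\delta\}}.
\]
These two sets have measure at most $Ca^{n-3}$ and $C\delta^{n-2}$, which gives (d).

The form $d\omega=d\chi\wedge\sigma\wedge d\psi$ is bounded by $C(n,\delta)/\varrho$. It is supported in a bounded part of the collar, of measure at most $C\varrho^{n-3}$. So its $L^{n/3}$ norm is at most $C(n,\delta)\varrho^{3(n-3)/n-1}$, which is (e).

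\emph{The form $\eta$.} Let $\beta$ be an $(n-3)$-form in $\nu$ and $\mu$ a $1$-form in $z$, both with integral $1$, supported in $\{|\nu|\leq\delta/8\}$ and $\{|z|\leq\delta/8\}$ respectively. As a form on $\Int D$, $\beta$ is closed, compactly supported and not of top degree. Hence $\beta=d\alpha$ with $\alpha$ compactly supported in $\Int D$.

Let $\theta_0(w)$ be a smooth function which is $0$ for $w\leq-\delta/8$ and $1$ for $w\geq\delta/8$. Fix a top degree form $\Phi$ on the $y$-space, independent of the parameters and supported in $\{|y|<1/64\}$, with the same integral $\pm1$ as $d\theta_0\wedge\beta\wedge\mu$. By the Poincar\'e lemma with compact supports,
\[
\Phi-d\theta_0\wedge\beta\wedge\mu=d\Upsilon
\]
for a form $\Upsilon$ on the $y$-space supported in $\{|y|<1/64\}$. Let $\theta(w)$ be $1$ for $w\leq w^*-\tau$ and $0$ for $w\geq w^*+\tau$, with $0\leq\theta\leq1$ and $|\theta'|\leq1/\tau$. Define
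\[
\eta=\Upsilon+\theta_0\,d(\theta\alpha)\wedge\mu.
\]
Since $d(\theta\alpha)=\beta$ for $w\leq w^*-\tau$, we get $d\eta=\Phi$. Now (a) and (c) follow.

\emph{Proof of} (b). The part of $\supp\eta$ outside the cap lies in $\{y\in R\}$, where $d\psi=0$. At a point of the cap in $\supp d\psi$ we have $|z|\leq\delta/8$ and $z^2+|\nu|^2\geq\delta^2$. Thus $|\nu|\geq\delta/2$, and $\chi=1$ there. Hence $\omega\wedge\eta=-d(\psi\sigma)\wedge\eta$ everywhere. Since $\psi=1$ on $\supp\Phi$, Stokes' theorem gives
\[
\int\omega\wedge\eta=-\int\psi\,\sigma\wedge d\eta=-\int\sigma\wedge\Phi=\pm1.\qedhere
\]
\end{proof}

\subsection{Placing the handles}\label{sec:placing}

The parameters are chosen in the order $a$, $r$, the tubes, $\tau$, $\delta$, $\varrho$. Let $c_0=c_0(n,K)$ be as in Lemma \ref{lem:link}. We first fix $a=a(n,K)$ so that, in Lemma \ref{lem:collar},
\begin{equation}\label{eq:a}
\|u_0\|_{L^{n/2}}\,\|d\eta\|\leq c_0/3.
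\end{equation}

Let $t$ be the signed distance to $S$. Let $r=1/N$, where $N$ is a large multiple of $N_0$. We require that $r<\eps/100$ and $\{|t|\leq300r\}\subset V$, and that $r$ is small compared to the curvature and the normal injectivity radius of $S$. One more smallness condition, depending only on $n,K,S$ and $\eps$, appears in Section \ref{sec:interpolation}.

Let $\{x_i\}$ be a maximal $50r$-separated subset of $S$. The closed balls $B_i=\overline B(x_i,20r)$ are disjoint. Let $\mathbf u=(1,0,\ldots,0)$, and let $m_i$ be a similarity of $\R^{n-1}$ of ratio $r$ with $m_i(0)=x_i$ and $m_i(\mathbf u)=x_i+r\nabla t(x_i)$. As $r$ is small, $|t(m_i(x))-r\,x\cdot\mathbf u|<r/10$ for $|x|\leq30$.

There are smooth embeddings $e_i:D\times[-1,6]\to\{|t|<10r\}$ with disjoint images, and smooth functions $\kappa_i:[-1,6]\to\R$, with the following properties.
\begin{itemize}
\item[(T1)] $e_i=m_i$ and $\kappa_i=0$ for $w\leq1$. The rest of the image of $e_i$ misses $B_j$ for $j\neq i$, and meets $B_i$ only in $m_i(\{w>1\})$.
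\item[(T2)] $\diam e_i(D\times\{w\})\leq14r$ for every $w$.
\item[(T3)] The curve $w\mapsto(e_i(0,w),\kappa_i(w))\in M$, $2\leq w\leq4$, passes within $\eps/4$ of every point of $S\times\T$.
\end{itemize}
To see this, note that $\{|t|<r\}\setminus\bigcup_jB_j$ is a connected open subset of $\R^{n-1}$, and $n-1\geq4$. So the $w$-axes of the $m_i$ can be continued, after they leave the balls $B_i$, to disjoint embedded arcs in this set, each passing close to every point of a fine net in $S$. Let $e_i$ taper inside $B_i$ and then run along a thin tubular neighborhood of the $i$-th arc. Let $\kappa_i$ increase by $1$ during each passage near a point of the net.

For $l\in\{0,\ldots,N-1\}$ define a map from the model space to $M$ by
\[
\iota_{il}(\xi,w,z)=\big(e_i(\xi,w),\;r(z+l)+\kappa_i(w)\big).
\]
It is a local diffeomorphism, is injective on $\{|z|<N/2\}$, and is a similarity on $\{w\leq1\}$. Choose $\tau$ so small that the image of every cap under every $\iota_{il}$ has diameter less than $\eps/2$. Property (T3) is unaffected by rotations. Hence, for all $i$, $l$ and $p_0\in S\times\T$,
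\begin{equation}\label{eq:cap}
\iota_{il}\text{ maps the cap at some }w^*\in[2,4]\text{ into }B(p_0,\eps).
\end{equation}

Transporting a form by $\iota_{il}$ does not change its norm on $\{w\leq1\}$. Elsewhere it changes the norm by at most a factor $\Theta$, which depends only on the $e_i$, the $\kappa_i$ and $r$. Since $n\geq5$, the exponents in Lemma \ref{lem:collar}(d) and (e) are positive. So we may choose $\delta$, and then $\varrho$, such that for all $w^*$
\begin{equation}\label{eq:deltarho}
\Theta\,\|u_1\|_{L^{n/2}}\|d\eta\|\leq c_0/3,\qquad\Theta^2\,\|d\omega\|\,\|\eta\|\leq c_0/3.
\end{equation}
By (\ref{eq:a}) and (\ref{eq:deltarho}), the transported forms and the set $\iota_{il}(A)$ satisfy (\ref{eq:small}).

\subsection{Construction of $h$ and $S^*$}

For fixed $(s,w,z)$, the slice of $\calR$ is empty or a ball $\{|\nu|\leq d_1\}$ with $d_1\leq1/32$. The slice of $\calL$ is empty or a shell $\{d_2\leq|\nu|\leq2\}$ with $d_2\geq\varrho$. The two sets are closed and disjoint. So a partition of unity gives a smooth function $\rho(s,w,z)\in(0,1/2]$, of period $1$ in $z$, such that
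\[
|\nu|<\rho\ \text{ on }\calR,\qquad|\nu|>\rho\ \text{ on }\calL,
\]
and $\rho=1/2$ unless $|s-\pi|<1$ and $-3/4<w<23/4$.

Let $b$ be a smooth function equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Let $h_0$ be the diffeomorphism of the model space which fixes $s,w,z$, and moves $\nu$ by the flow of the vector field $-b(|\nu|)\nu$ for time $\log(1/2\rho)$. It maps $\{|\nu|=1/2\}$ onto $\{|\nu|=\rho\}$, and commutes with $z\mapsto z+1$. By compactness and periodicity there is $0<\tau'<1/4$ such that
\begin{equation}\label{eq:margin}
h_0^{-1}(\calR)\subset\{|\nu|\leq\tfrac12-\tau'\},\qquad h_0^{-1}(\calL)\subset\{|s-\pi|\leq\tfrac12,\ \tfrac12+\tau'\leq|\nu|\leq2\}.
\end{equation}
Define $h$ by $h\circ\iota_{i0}=\iota_{i0}\circ h_0$ for every $i$, and as the identity off the images of these maps. Then $h$ commutes with $T_{1/N}$, and by (T2) it moves points by at most $14r$. This proves Lemma \ref{lem:main}(b).

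Let $Y^+$ and $Y^-$ be the closed $1/10$-neighborhoods in $\R^{n-1}$ of the segments $[4,12]\mathbf u$ and $[-12,-5]\mathbf u$. Define
\begin{align*}
X^+&=\{t\geq10r\}\cup\bigcup_im_i(Y^+)\cup\bigcup_ie_i\big(\{|\nu|\leq\tfrac12-\tau'\}\big),\\
X^-&=\{t\leq-10r\}\cup\bigcup_im_i(Y^-)\cup\bigcup_ie_i\big(\{|s-\pi|\leq\tfrac12,\ \tfrac12+\tau'\leq|\nu|\leq2\}\big).
\end{align*}
These closed sets are disjoint by (T1). They are connected, because $n-3\geq2$ and $m_i(Y^\pm)$ joins the $i$-th tube to $\{\pm t\geq10r\}$. By Lemma \ref{lem:wall} some wall $S^*$ separates them, and Lemma \ref{lem:main}(a) follows. Let
\[
W=\R^{n-1}\setminus(X^+\cup X^-),\qquad Z=\{|t|\leq22r\}\times\T.
\]
The map $h$ is the identity on $\{|t|\geq10r\}\times\T$ and on the sets $m_i(Y^\pm)\times\T$. Together with (\ref{eq:margin}), this shows that $h(W\times\T)\subset Z$, and that $h(W\times\T)$ misses each of the sets
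\begin{equation}\label{eq:free}
\{|t|\geq10r\}\times\T,\qquad m_i(Y^\pm)\times\T,\qquad\iota_{il}(\calR),\qquad\iota_{il}(\calL).
\end{equation}

\subsection{The two sides stay together}

Let $F,p_0$ and $f$ be as in Lemma \ref{lem:main}(c). Fix $i$ and $l$, and put
\[
p=(x_i,lr),\qquad\Lambda_p=|f(B(p,200r))|^{1/n}.
\]
Let $\Delta_p$ be the intrinsic ball in $S$ with center $x_i$ and radius $100r$, multiplied by $[lr-r,lr+r]$. The sets $\Delta_p$ cover $S\times\T$. Using normal coordinates, we identify a neighborhood of $S\times\T$ with a subset of $(S\times\T)\times\R$. Let
\[
Q_p^\pm=\Delta_p\times\{11r\leq\pm t\leq22r\}.
\]

\begin{lemma}\label{lem:together}
$\diam f(Q_p^+\cup Q_p^-)\leq C(n,K)\,\Lambda_p$.
\end{lemma}

\begin{proof}
Consider the sets
\begin{align*}
G^+&=Q_p^+\cup\big(m_i([4,12]\mathbf u)\times\{lr\}\big)\cup\iota_{il}(\{|y|\leq1/64\}),\\
G^-&=Q_p^-\cup\big(m_i([-12,-5]\mathbf u)\times\{lr\}\big)\cup\iota_{il}(A).
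\end{align*}
Both are connected. For $G^-$, note that each point of $A$ can be joined within $A$ to $\{|\nu|=1\}$ by increasing $|\nu|$, and that $-5\mathbf u$ has $s=\pi$ and $|\nu|=1$. Both sets lie in $B(p,199r)$.

Since $\delta,\varrho<a/4$, there is $c=c(n)>0$ such that the $car$-neighborhoods of $G^\pm$ lie in the union of the sets (\ref{eq:free}). So these neighborhoods miss $F$. As $a$ depends only on $n$ and $K$, Lemma \ref{lem:osc} gives
\begin{equation}\label{eq:diam}
\diam f(G^\pm)\leq C(n,K)\,\Lambda_p.
\end{equation}

Choose $w^*$ as in (\ref{eq:cap}), and transport the corresponding forms $\omega,\eta$ by $\iota_{il}$. By Lemma \ref{lem:collar}(a), (\ref{eq:cap}) and (\ref{eq:free}), they are compactly supported in $\Omega=(V\times\T)\setminus F$. This is the only place where we use that $F$ misses $B(p_0,\eps)$. We saw in Section \ref{sec:placing} that they satisfy (\ref{eq:small}). The set $\iota_{il}(A)$ lies in $G^-$, and the support of the transported $d\eta$ lies in $G^+$. Hence Lemma \ref{lem:link}, with $B=B(p,200r)$, and Lemma \ref{lem:collar}(b),(c) give
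\[
\dist\big(f(G^-),f(G^+)\big)\leq C(n,K)\,\Lambda_p.
\]
Combining this with (\ref{eq:diam}) proves the lemma.
\end{proof}

\subsection{Construction of $f^\sharp$}\label{sec:interpolation}

Write points of $Z$ as $(\zeta,t)$, with $\zeta\in S\times\T$ and $|t|\leq22r$. Let $t^-$ and $t^+$ be the increasing affine maps of $[-22r,22r]$ onto $[-22r,-11r]$ and $[11r,22r]$, respectively. On $Z$ define
\[
f^\sharp(\zeta,t)=\frac{22r-t}{44r}\,f(\zeta,t^-(t))+\frac{22r+t}{44r}\,f(\zeta,t^+(t)),
\]
and let $f^\sharp=f$ elsewhere. The two definitions agree on $\partial Z$, and $f$ is QC on $\{|t|>10r\}$. Hence $f^\sharp\in W^{1,n}_{loc}$. Its values lie in the convex hull of $f(V\times\T)$. By Lemma \ref{lem:together},
\[
\int_Z|Df^\sharp|\leq C\int_{\{11r\leq|t|\leq22r\}}|Df|+C\,r^{n-1}\sum_p\Lambda_p.
\]
Here and below $C=C(n,K,S)$. The domain of the integral on the right has measure at most $Cr$. There are at most $Cr^{1-n}$ points $p$, and the balls $B(p,200r)$ have bounded overlap, so $\sum_p\Lambda_p^n\leq C|f(V\times\T)|$. Applying H\"older's inequality to both terms, we obtain
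\[
\int_Z|Df^\sharp|\leq C\,r^{(n-1)/n}\,|f(V\times\T)|^{1/n}.
\]
The constant does not depend on $r$, on the tubes, or on $\tau,\delta,\varrho$. So $r$ could be chosen in Section \ref{sec:placing} to satisfy $Cr^{(n-1)/n}\leq\eps$. This completes the proof of Lemma \ref{lem:main}.\qed

\section{Corrugations: Proof of Lemma \ref{lem:corrugation}}\label{sec:corrugation}

This is the Nash--Kuiper construction \cite{Nash,Kui}. We give the details, since we need the result to be an ambient diffeomorphism.

We work in the quotient of $W\times\T$ by $T_{1/N_0}$, and denote by $\Sigma$ the image of $S\times\T$. A compactly supported diffeomorphism of the quotient which moves points very little lifts to one which commutes with $T_{1/N_0}$. A local diffeomorphism which moves points very little, and is the identity outside a compact set, is a covering map of degree one on each component. Hence it is a diffeomorphism.

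Choose an invariant metric $\gamma$ on $\Sigma$ such that $\gamma-g|_\Sigma$ is positive definite. By Nash's decomposition lemma \cite{Nash}, $\gamma-g|_\Sigma$ is a finite sum of terms $a^2d\varphi^2$. Here $\varphi$ is a smooth function without critical points on an open subset of $\Sigma$, and $a$ is smooth and compactly supported in that subset. We add these terms one at a time.

\subsection{Adding one term}

For $\alpha\in\R$ let $b$ be the number, with the sign of $\alpha$, for which the mean of $\sqrt{1+b^2\cos^2\theta}$ over a period is $\sqrt{1+\alpha^2}$. This mean is a smooth function of $b^2$ with positive derivative, so $b$ depends smoothly on $\alpha$. Parametrize the graph of $b\sin$, starting at the origin, with constant speed $\sqrt{1+\alpha^2}$, as
\[
\theta\mapsto\big(\theta+\Gamma_1(\alpha,\theta),\,\Gamma_2(\alpha,\theta)\big).
\]
The functions $\Gamma_j$ are smooth, are $2\pi$-periodic in $\theta$, and vanish for $\alpha=0$. They satisfy
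\begin{equation}\label{eq:kuiper}
1+\partial_\theta\Gamma_1>0,\qquad(1+\partial_\theta\Gamma_1)^2+(\partial_\theta\Gamma_2)^2=1+\alpha^2.
\end{equation}

Let $(y,t)\in\Sigma\times(-t_1,t_1)$ be normal exponential coordinates for $g$. Let $\chi(t)\in[0,1]$ be a compactly supported cutoff with $\chi=1$ near $0$. Using $g|_\Sigma$, put $\zeta=\nabla\varphi/|\nabla\varphi|^2$ and $\alpha=a|\nabla\varphi|$. For large $m$ define
\[
\phi(y,t)=\Big(\exp^\Sigma_y\big(m^{-1}\chi(t)\,\Gamma_1\,\zeta\big),\;t+m^{-1}\chi(t)\,\Gamma_2\,|\zeta|\Big),
\]
where the $\Gamma_j$ are evaluated at $(\alpha(y),m\varphi(y))$. We extend $\phi$ by the identity. It moves points by $O(1/m)$. Up to an error $O(1/m)$ in local coordinates, $D\phi$ fixes $\partial_t$ and sends $\xi\in T\Sigma$ to
\[
\xi+\chi\,d\varphi(\xi)\big(\partial_\theta\Gamma_1\,\zeta+\partial_\theta\Gamma_2\,|\zeta|\,\partial_t\big).
\]
The determinant of this linear map is $1+\chi\,\partial_\theta\Gamma_1$, which is bounded away from zero by (\ref{eq:kuiper}). So $\phi$ is a diffeomorphism for large $m$. The vector $\xi-d\varphi(\xi)\zeta$ is orthogonal to $\zeta$. Hence, at $t=0$, (\ref{eq:kuiper}) gives
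\[
(\phi^*g)|_\Sigma=g|_\Sigma+a^2d\varphi^2+O(1/m).
\]

Replace $g$ by $\phi^*g$, and repeat with the next term. After finitely many steps, with arbitrarily small total displacement, we obtain a pullback $g'$ of $g$ such that $g'|_\Sigma$ is $\sqrt\lambda$-close to $\gamma$.

\subsection{The normal direction}

Now let $(y,t)$ be the Euclidean normal coordinates. Write the $g'$-unit normal to $\Sigma$ as $c\,\partial_t+\xi$, where $c>0$ and $\xi$ is tangent to $\Sigma$. Given a small $\epsilon>0$, choose a smooth function $\kappa(t)$ supported near $0$, with
\[
\kappa(0)=0,\qquad\kappa'(0)=1,\qquad-\epsilon\leq\kappa'\leq1,\qquad|\kappa|\leq\epsilon.
\]
Let
\[
\phi(y,t)=\big(\exp^\Sigma_y(\kappa(t)\xi(y)),\;t+(c(y)-1)\kappa(t)\big).
\]
Up to an error $O(\epsilon)$, $D\phi$ is triangular, with diagonal entries $1,\ldots,1$ and $1+(c-1)\kappa'$. These are bounded away from zero, so $\phi$ is a diffeomorphism for small $\epsilon$. It fixes $\Sigma$, and along $\Sigma$ it sends $\partial_t$ to the unit normal. Thus $\phi^*g'=g'|_\Sigma+dt^2$ at the points of $\Sigma$. By continuity, $\phi^*g'$ is $\lambda$-close to the invariant metric $\gamma+dt^2$ near $\Sigma$. The lift of the composition of all these maps is the required $h'$.\qed

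\section{Remarks and Open Problems}\label{sec:remarks}

\subsection{Bi-Lipschitz maps}

The map constructed in Section \ref{sec:nonremovable} satisfies $|Df|,|Df^{-1}|\leq4$ off $E$, but is not $4$-Lipschitz, nor even QC. On the other hand, let $F$ be as in Theorem \ref{thm:main}(iii). A homeomorphism of $\R^n$ which is locally $L$-bi-Lipschitz off $F$ is QC by that theorem. Since $F$ and its image are null sets, it is $L$-bi-Lipschitz. So Theorems \ref{thm:union}, \ref{thm:local} and \ref{thm:cantor} also hold for removability in the class of locally bi-Lipschitz homeomorphisms with a uniform constant.

\subsection{Dimensions three and four}

The assumption $n\geq5$ is essential to Lemma \ref{lem:collar}. The sheet $\{\nu=0\}$ has dimension $3$, and the collar estimate expresses the fact that it has zero $(n/3)$-capacity. This fails for $n=4$, where the sheet is a hypersurface. We do not know whether another kind of handle can take its place.

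\begin{question}
Is the union of two removable compact sets in $\R^3$, or in $\R^4$, removable?
\end{question}

\end{document}
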